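\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand\A{\mathbb A}
\newcommand\Af{\mathcal A}
\newcommand\aug{\mathfrak a}
\newcommand\Aut{\operatorname{\sf Aut}}
\newcommand\DL{\mathsf{DL}}
\newcommand\F{\mathbb F}
\newcommand\Ga{\Gamma}
\newcommand\ga{\gamma}
\newcommand\Hom{\operatorname{\sf Hom}}
\newcommand\hor{\mathfrak h}
\newcommand\Hor{\mathfrak H}
\newcommand\ks{\mathsf k}
\newcommand\om{\omega}
\newcommand\SF{\mathfrak S}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}

\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
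\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{rmk}[equation]{Remark.}

\begin{document}
\title{Algebraic rigidity of horocyclic products of trees, and a Tits alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20E08, 20F16, 20F50}
\keywords{Diestel-Leader graph, lamplighter group, quasi-isometric rigidity,
locally finite group, cube complex, Tits alternative}

\begin{abstract}
Let $\DL_d(q)$ be the horocyclic product of $d$ homogeneous trees of degree
$q+1$. We prove that for $d\ge3$, every finitely generated group quasi-isometric
with $\DL_d(q)$ is virtually solvable. More precisely, it has a subgroup of
finite index of the form $N\rtimes\Z^{d-1}$, with $N$ nilpotent of finite
exponent. The same holds for $d=2$ when $q$ is a prime power, and thus for all
groups quasi-isometric with the lamplighter group $(\Z/2\Z)\wr\Z$. We also
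determine exactly for which $q$ the quasi-isometry class of $\DL_2(q)$ contains
only virtually solvable groups. These results come from a structure theorem for
groups that act properly on a product of trees and fix an end of each. That
theorem also yields a Tits alternative which requires no bound on torsion: a
finitely presented group acting properly on a CAT(0) cube complex of bounded
degree is virtually solvable or contains a non-abelian free group. Finally, we
show that some of the graphs $\DL_d(q)$ are not Cayley graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $T$ be a locally finite tree with a distinguished end $\om$. The vertices on
the ray from $x$ to $\om$ are the \emph{ancestors} of $x$. The one adjacent to
$x$ is its \emph{predecessor} $x^-$, and $x$ is a \emph{successor} of $x^-$. A
\emph{Busemann function} is a map $\hor:T\to\Z$ with $\hor(x)=\hor(x^-)+1$.
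Taking $d\ge2$ copies of the homogeneous tree $\T_q$ of degree $q+1\ge3$, one
forms the \emph{horocyclic product}
\begin{equation}\label{eq:DL}
\DL_d(q)=\{x_1\cdots x_d\in\T_q^{\,d}:\hor(x_1)+\dots+\hor(x_d)=0\}\,,
\end{equation}
in which an edge moves exactly two coordinates, each by one step. The
\emph{height} $\Hor(x)=\bigl(\hor(x_1),\dots,\hor(x_d)\bigr)$ takes its values
in the lattice $\A_{d-1}$ of integer vectors with sum $0$.

{\sc Bartholdi, Neuhauser and Woess}~\cite{BNW} showed that
$\Aut(\DL_d(q))=\SF_d\ltimes\Af$, where the symmetric group $\SF_d$ permutes the
coordinates, and the transitive group $\Af$ acts on each tree separately, fixing
its end. They also showed that $\DL_d(q)$ is quasi-isometric with $\DL_d(q^s)$,
and that for large $s$ the latter is a Cayley graph of a metabelian group. These
groups include the lamplighter groups ($d=2$) and their finitely presented
overgroups found by Baumslag ($d=3$).

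This paper is about the converse question: what can one say about an
\emph{arbitrary} group that is quasi-isometric with $\DL_d(q)$\,?

The geometric side of this question is understood. The quasi-isometries of
$\DL_d(q)$ were described by {\sc Eskin, Fisher and Whyte}~\cite{EFW} for $d=2$,
and by {\sc Dymarz, Peng and Taback}~\cite{DPT}, following {\sc Peng}~\cite{Pe},
for $d\ge3$. Such a description leads to an action on a product of trees.
However, the automorphism groups of trees are far from linear, and an algebraic
conclusion does not follow as it does for lattices in solvable Lie groups.
Indeed, $F\wr\Z$ has Cayley graph $\DL_2(|F|)$ for every non-trivial finite
group $F$. This is the kind of example by which {\sc Dyubina}~\cite{Dy} showed
that virtual solvability is not a quasi-isometry invariant. {\sc Cornulier,
Fisher and Kashyap}~\cite{CFK} characterized the co-compact lattices for $d=2$
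by the existence of two commensurated subgroups, and built further examples from
Heisenberg groups. To our knowledge, it was not known for any pair $(d,q)$ that
all groups quasi-isometric with $\DL_d(q)$ are virtually solvable.

\begin{thm}\label{thm:main}
Let $d\ge3$, or let $d=2$ and $q$ be a prime power. Then every finitely
generated group quasi-isometric with $\DL_d(q)$ has a subgroup of finite index
of the form $N\rtimes\Z^{d-1}$, where $N$ is nilpotent of finite exponent.
\end{thm}

By the examples of~\cite{CFK}, ``nilpotent'' cannot be replaced with ``abelian''
in this theorem. For two trees, we find the exact extent of Dyubina's
phenomenon.

\begin{thm}\label{thm:two}
Let $q\ge2$. Every finitely generated group quasi-isometric with $\DL_2(q)$ has
a subgroup of finite index of the form $H\rtimes\Z$, where $H$ is locally finite
of finite exponent. All of these groups are virtually solvable if and only if no
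non-abelian finite simple group has order dividing a power of $q$.
\end{thm}

The last condition holds when $q$ is odd or has at most two prime divisors, by
the theorems of Feit-Thompson and Burnside.

Our algebraic arguments do not use co-compactness, and they apply well beyond
the graphs \eqref{eq:DL}. {\sc Sageev and Wise}~\cite{SW} proved the Tits
alternative for groups acting properly on finite-dimensional CAT(0) cube
complexes, provided that the orders of the finite subgroups are bounded. Without
this proviso, it was known that a group with no non-abelian free subgroup is
virtually (locally finite)-by-abelian; see {\sc Caprace and Sageev}~\cite{CS}
and Caprace's appendix to~\cite{CFI}. We obtain the following. Here
\emph{bounded degree} refers to the $1$-skeleton, and \emph{proper} means that
the vertex stabilizers are finite.

\begin{thm}\label{thm:tits}
Let $\Ga$ be a finitely generated group that acts properly on a {\rm CAT(0)}
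cube complex of bounded degree and has no non-abelian free subgroup. Then $\Ga$
has a subgroup of finite index of the form $H\rtimes\Z^n$, where $H$ is locally
finite of finite exponent. If $\Ga$ is finitely presented, then $H$ can be taken
nilpotent, so that $\Ga$ is virtually solvable.
\end{thm}

Finite presentability is needed for the last statement, as $A_5\wr\Z$ acts
properly on a product of two homogeneous trees. The degree bound is needed as
well: Thompson's group $F$ acts properly on a locally finite CAT(0) cube
complex, see {\sc Farley}~\cite{Fa}.

In \S\ref{trees}, we consider a group acting properly on a product of trees and
fixing an end of each. Its subgroup $H$ of height-preserving elements is
exhausted by finite groups indexed by intervals of integers. Their growth
attaches a positive integer to every invariant section of $H$, and this integer
equals $1$ only for finite sections.

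In \S\ref{quotients}, we prove that every infinite invariant section has
infinitely many homomorphisms to one fixed finite group. It follows that $H$ has
a finite series whose factors are finite or subdirect powers of finite simple
groups.

In \S\ref{nilpotent}, we show that $H$ is virtually nilpotent if no two of the
relevant trees have opposite Busemann characters, or if only one prime is
involved. The closest earlier results are those of {\sc Gl\"ockner and
Willis}~\cite{GW1,GW2} on composition series and nilpotency of locally compact
contraction groups. We cannot apply them, because contraction subgroups of tree
automorphisms need not be closed, and we argue with finite groups instead.

In \S\ref{qi} we deduce Theorems \ref{thm:main} and \ref{thm:two}. This is where
the results of \cite{EFW} and \cite{DPT} enter; we quote them without proof. In
\S\ref{cubes} we deduce Theorem~\ref{thm:tits}.

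Finally, in \S\ref{cayley}, a short count of the same finite groups answers a
question left open in \cite[\S3]{BNW}: not every $\DL_d(q)$ is a Cayley graph.

\section{Groups acting on products of trees}\label{trees}

Throughout \S\S\ref{trees}--\ref{nilpotent}, a group $\Ga$ acts on locally
finite trees $T_1,\dots,T_d$ and fixes an end $\om_i$ of each $T_i$. The
\emph{Busemann character} $h_i:\Ga\to\Z$ is given by $h_i(g)=\hor(gx)-\hor(x)$
for $x\in T_i$. We assume:
\begin{equation}\label{eq:setting}
\text{$\Ga$ acts properly on $T_1\times\dots\times T_d$, and every $h_i$ is
non-zero.}
\end{equation}
Put $H=\bigcap_i\ker h_i$, so that $\Ga/H\cong\Z^n$ for some $n$. An element of
$\ker h_i$ fixes all but finitely many vertices of each ray to $\om_i$, and if
it fixes a vertex, then it fixes all its ancestors. In particular, $H$ is
locally finite. We write ${}^gX=gXg^{-1}$.

Call $\ga\in\Ga$ \emph{regular} if $h_i(\ga)\ne0$ for all $i$, and fix such an
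element. It translates along an axis in $T_i$ with one end at $\om_i$. Choose a
vertex $o_i$ on that axis. For $I\subset\{1,\dots,d\}$, let $L_I$ be the
subgroup of $H$ fixing all $o_i$ with $i\in I$. Set
$$
L^+=L_{\{i\,:\,h_i(\ga)>0\}}\quad\text{and}\quad L^-=L_{\{i\,:\,h_i(\ga)<0\}}\,.
$$
For lattices in $\Aut(\DL_2(q))$, such a pair of subgroups is the starting point
of~\cite{CFK}. We have ${}^\ga L^+\le L^+$ and $L^-\le{}^\ga L^-$, both of
finite index. Let $\Delta=[{}^\ga L^-:L^-]$.

A \emph{section} is a group $K=N/M$, where $M\trianglelefteq N\le H$ are both
normalized by $\ga$. For integers $a,b$, we define the \emph{windows}
$$
N[a,b]=N\cap{}^{\ga^a}\!L^+\cap{}^{\ga^b}\!L^-\quad\text{and}\quad
K[a,b]=N[a,b]M/M\cong N[a,b]/M[a,b]\,.
$$
They are finite by properness. They increase with the interval $[a,b]$, their
union is $K$, and $\ga$ maps $K[a,b]$ onto $K[a+1,b+1]$.

\begin{lem}\label{lem:windows}
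Let $K=N/M$ be a section.

{\rm (a)} Lengthening a window of $K$ by one step, on either side, multiplies
its order by at most $\Delta$.

{\rm (b)} There are positive integers $r$ and $e(K)$ such that for $b-a\ge r$,
$$
\bigl[K[a,b+1]:K[a,b]\bigr]=e(K)\quad\text{and}\quad
K[a,b+1]=K[a,b]\,K[a+1,b+1]\,.
$$

{\rm (c)} We have $e(N)=e(M)e(K)$ and $e(N)=[N\cap L^+:N\cap{}^\ga L^+]$. The
section $K$ is finite if and only if $e(K)=1$.

{\rm (d)} The subgroups of $H$ normalized by $\ga$ satisfy the ascending chain
condition.
\end{lem}

\begin{proof}
Let $n_j=|N[0,j]|$. The ratio $n_{j+1}/n_j$ is an integer and is at most
$\Delta$. Indices do not grow under homomorphisms, so (a) follows. Since
$N[0,j]\cap N[1,j+1]=N[1,j]$,
$$
n_{j+1}\ge\bigl|N[0,j]\,N[1,j+1]\bigr|=n_j^2/n_{j-1}\,.
$$
Thus the ratios are non-decreasing, hence eventually constant, and from then on
equality holds in the display. This proves (b) for $N$, likewise for $M$, and
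therefore for $K$, with $e(K)=e(N)/e(M)$. Letting $j\to\infty$ in
$[N[0,j]:N[1,j]]$ gives the second formula in (c). The windows of $K$ have
bounded order precisely when $e(K)=1$. By (b), every $N$ is generated by the
$\langle\ga\rangle$-conjugates of one finite group $N[0,r]$, which implies (d).
\end{proof}

By (b), $\log|K[a,b]|=O(b-a+1)$, and for $b-a\ge r$ the window $K[a,b]$ is
generated by the translates $K[j,j+r]$ with $a\le j\le b-r$. Consequently,
$e(K)$ is the largest exponential growth rate of
$|\langle P,{}^\ga P,\dots,{}^{\ga^j}\!P\rangle|$ for finite $P\le K$. In
particular, \emph{$e(K)$ depends only on the automorphism of $K$ induced by
$\ga$.} It is a discrete relative of Willis' scale function.

\begin{pro}\label{pro:split}
There is a subgroup $Q\cong\Z^n$ of the centralizer $C_\Ga(\ga)$ such that
$H\rtimes Q$ has finite index in $\Ga$.
\end{pro}

\begin{proof}
Let $g\in H[a,b+1]$ with $b-a\ge r$. By Lemma \ref{lem:windows}(b),
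$g=x\cdot{}^\ga y$ with $x,y\in H[a,b]$. Then $g\ga=x\ga y$ is $H$-conjugate to
$(yx)\ga$, and $yx$ lies in the shorter window $H[a,b]$. Also, $g\ga$ is
$H$-conjugate to $\ga g={}^\ga g\cdot\ga$, so that we may shift the window in
either direction. Hence each element of $H\ga$ is $H$-conjugate to an element of
the finite set $H[0,r]\ga$.

The group $\Ga$ permutes these finitely many classes, and the stabilizer of the
class of $\ga$ is $HC_\Ga(\ga)$. Moreover, $C_H(\ga)\le L^+\cap L^-$ is finite.
Thus $C_\Ga(\ga)$ is finite-by-$\Z^n$, and it has a free abelian subgroup $Q$ of
finite index.
\end{proof}

From now on, we replace $\Ga$ with $H\rtimes Q$, and $\ga$ with a power that
lies in $Q$. \emph{All sections will be $Q$-invariant,} and ``invariant'' refers
to $Q$. A section $N/M$ is \emph{normal} if $M$ and $N$ are normal in $\Ga$. The
group $Q$ acts by translations on the axes of $\ga$. So the same $o_i$ serve for
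all regular elements of $Q$, and there is a constant $C$ with
\begin{equation}\label{eq:shift}
{}^uK[a,b]\le K\bigl[a-C|u|,\,b+C|u|\bigr]\qquad(u\in Q)\,,
\end{equation}
where $|u|$ is a word length on $Q$.

\begin{dfn}\label{def:tame}
The tree $T_i$ is \emph{active} if $H$ fixes none of its vertices. The action is
\emph{tame} if there are no two active trees $T_i$, $T_j$ such that $h_i$ is a
negative multiple of $h_j$.
\end{dfn}

If $T_i$ is not active, then the fixed vertices of $H$ form a $\Ga$-invariant
subtree. It contains the axis of $\ga$, so that $L_{\{i\}}=H$.

\begin{lem}\label{lem:fp}
If $\Ga$ is finitely presented, then the action is tame.
\end{lem}

\begin{proof}
Suppose that $h_i$ is a negative multiple of $h_j$. As $\Ga$ is finitely
presented and has no non-abelian free subgroup, a theorem of {\sc Bieri and
Strebel}~\cite{BS} provides a finitely generated subgroup $A$ and
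$t\in\Ga\setminus\ker h_i$ such that $\ker h_i=\bigcup_{k\ge0}t^{-k}At^k$.
Exchanging $i$ and $j$ if necessary, we assume that $h_i(t)<0$. The group $A$
fixes a vertex $v$ on the axis of $t$ in $T_i$. Then $t^{-k}At^k$ fixes
$t^{-k}v$, and hence its ancestor $v$. Thus $T_i$ is not active.
\end{proof}

Tameness will be used only through the next lemma.

\begin{lem}\label{lem:rank}
If the action is tame, then no infinite section is centralized by a subgroup of
$Q$ of rank $n-1$.
\end{lem}

\begin{proof}
Let $Q_0$ have rank $n-1$ and centralize $K=N/M$. The characters $h_i$ that
vanish on $Q_0$ are proportional. By tameness, there is $b\in Q$ on which all of
them are non-zero, and on which those of active trees are negative. Choose
$u\in Q_0$ on which all the other $h_i$ are non-zero, and let
$I=\{i:h_i(u)>0\}$. On the monoid $Q_I=\{a\in Q:h_i(a)\ge0\text{ for }i\in I\}$,
consider
$$
\mu(a)=\frac{[N\cap L_I:N\cap{}^aL_I]}{[M\cap L_I:M\cap{}^aL_I]}\,.
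$$
This function is multiplicative and $\ge1$.

For large $j$, both $u^jb$ and $u^jb^{-1}$ lie in $Q_I$. Furthermore, $u^jb$ is
regular, and its group $L^+$ is $L_I$, since trees that are not active do not
contribute. By Lemma \ref{lem:windows}(c), $\mu(u^jb)$ is the number $e(K)$
computed for $u^jb$. All elements $u^jb$ induce the same automorphism of $K$, so
this number does not depend on $j$. Therefore $\mu(u)=1$, and
$\mu(u^jb)\,\mu(u^jb^{-1})=1$. It follows that $\mu(u^jb)=1$, and $K$ is finite.
\end{proof}

\section{Finite quotients}\label{quotients}

For a finite group $G$, let $G^\circ$ be the intersection of the kernels of all
homomorphisms $G\to\SF_\Delta$. An inverse limit of non-empty finite sets is
non-empty. Hence, for any section $K$,
\begin{equation}\label{eq:konig}
\begin{gathered}
\text{if $x\in K$ lies in no $K[a,b]^\circ$, then}\\
\text{some homomorphism $K\to\SF_\Delta$ is non-trivial on $x$.}
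\end{gathered}
\end{equation}

\begin{pro}\label{pro:hom}
If $K$ is an infinite section, then $\Hom(K,\SF_\Delta)$ is infinite.
\end{pro}

\begin{proof}
By Lemma \ref{lem:windows}(a), every section is the union of a chain of windows
$G_0\le G_1\le\cdots$ with $[G_{j+1}:G_j]\le\Delta$.

Suppose that $\Hom(K,\SF_\Delta)$ is finite. Then $K$ has finitely many proper
subgroups of index at most $\Delta$, and some $G_j$ lies in none of them. This
$G_j$ maps onto every finite quotient of $K$. Indeed, otherwise the last $G_k$
which does not map onto that quotient would have an image of index at most
$\Delta$. So the finite quotients of $K$ have bounded order, and $K$ has a
smallest subgroup of finite index. We pass to this subgroup, and then, by Lemma
\ref{lem:windows}(d), to its quotient by a maximal proper invariant normal
subgroup. Thus we may assume that $K\ne1$ has no non-trivial finite quotient,
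and no invariant normal subgroups besides $1$ and $K$.

Let $(G_j)$ now be a chain for this $K$. Restriction of homomorphisms and the
action on $G_{j+1}/G_j$ show that
$$
G_j^\circ\le G_{j+1}^\circ\le G_j\,,\quad\text{whence}\quad
G_j^\circ\trianglelefteq G_{j+1}^\circ\,.
$$
By \eqref{eq:konig}, some $G_j^\circ$ is non-trivial. Let $P$ be a simple
subnormal subgroup of it. Then $P$ is subnormal in $G_k$ for all $k\ge j$, and
thus in every finite subgroup of $K$ that contains it. The conjugates of $P$
under $K\rtimes Q$ have the same property, and they generate $K$.

Distinct non-abelian simple subnormal subgroups of a finite group commute. So if
$P$ is non-abelian, then $K$ is a direct sum of copies of $P$ and has a
non-trivial finite quotient, a contradiction.

Hence $P$ has prime order $p$. Subnormal $p$-subgroups of a finite group
generate a $p$-group, so all windows of $K$ are $p$-groups. If $K$ were abelian,
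it would have exponent $p$, and hence a quotient of order $p$. Therefore $K=K'$,
and there is $c$ with $K[0,r]\le K[-c,r+c]'$. By translation and Lemma
\ref{lem:windows}(b), $K[a,b]\le K[a-c,b+c]'$ whenever $b-a\ge r$. Iterating, we
get
$$
1\ne K[0,r]\le K[-jc,\,r+jc]^{(j)}\quad\text{for all }j\,.
$$
A finite $p$-group whose $j$-th derived subgroup is non-trivial has class at
least $2^j$, and so has order at least $p^{2^j}$. This contradicts
$\log|K[-jc,r+jc]|=O(j)$.
\end{proof}

\begin{lem}\label{lem:simple}
Every infinite section $K$ has a characteristic subgroup $K_1$ of finite index
with the following property. For some finite simple group $S$, the set
$\Hom(K_1,S)$ is infinite, and all but finitely many of its elements are
surjective.
\end{lem}

\begin{proof}
Consider the pairs $(K_1,S)$ with $K_1$ characteristic of finite index, $S$
finite, and $\Hom(K_1,S)$ infinite. They exist by Proposition \ref{pro:hom}.
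Choose one with $|S|$ minimal. Then only finitely many homomorphisms have a
proper image.

Suppose that $S_0$ is a proper non-trivial normal subgroup of $S$. The finitely
many homomorphisms $K_1\to S/S_0$ have a common kernel $K_2$, which is
characteristic of finite index. Each homomorphism $K_1\to S$ restricts to one of
the finitely many homomorphisms $K_2\to S_0$, and each of these has only
finitely many extensions to $K_1$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:series}
The group $H$ has a finite series of subgroups, normal in $\Ga$, in which every
infinite factor is a subdirect power of a finite simple group $S$ provided by
Lemma \ref{lem:simple}. All prime divisors of these $|S|$ divide $e(H)$. In
particular, $H$ has finite exponent.
\end{thm}

\begin{proof}
If $H$ is infinite, apply Lemma \ref{lem:simple} to $K=H$, and let $K_2$ be the
common kernel of the surjections $K_1\to S$. Then $E=K_1/K_2$ is an infinite
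subdirect power of $S$, so that $e(K_2)<e(H)$. We continue with $K_2$, and the
process stops after finitely many steps.

The group $E$ maps onto $S^k$ for every $k$. Hence $|S|^k$ divides
$|E[0,r]|\,e(E)^j$ for some $j$, and every prime divisor of $|S|$ divides
$e(E)$. By Lemma \ref{lem:windows}(c), $e(E)$ divides $e(H)$. The same applies
to the later factors.
\end{proof}

\section{Solvability and nilpotency}\label{nilpotent}

The aim of this section is the following structure theorem.

\begin{thm}\label{thm:nilpotent}
Suppose that the action is tame, or that $e(H)$ is a power of a prime. Then $H$
has a nilpotent subgroup of finite index which is normal in $\Ga$.
\end{thm}

We first exclude non-abelian simple factors. Then we study how one abelian
factor acts on another.

\medskip\noindent
{\bf A. Non-abelian factors.}

\smallskip\noindent
For a two-sided subshift $X$ over a finite alphabet, let $p_X(m)$ be the number
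of its words of length $m$. The next lemma uses the method of asymptotic pairs
of {\sc Donoso, Durand, Maass and Petite}~\cite{DDMP}; see also {\sc Cyr and
Kra}~\cite{CK}.

\begin{lem}\label{lem:subshift}
Let $X$ be an infinite subshift with $p_X(m)=O(m)$. Let $Q\cong\Z^n$ act on $X$
by homeomorphisms, with $\ga\in Q$ acting as the shift. Then some non-periodic
point is fixed by a subgroup of rank $n-1$.
\end{lem}

\begin{proof}
It suffices to find a non-periodic point whose shift orbit is preserved by a
subgroup of finite index. The elements of $Q$ act by sliding block codes.

\smallskip
\underline{Case 1:} some non-periodic point has a period $\ell$ on a left
half-line. The set of all non-periodic points with period $\ell$ on a left
half-line is $Q$-invariant. It consists of the shifts of the points of
$$
Z=\{z\in X: z_i=z_{i-\ell}\text{ for all }i<0,\ z_0\ne z_{-\ell}\}\,.
$$
Take $k$ points of $Z$, and $s$ such that their restrictions to $[-s,s]$ are
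distinct. Their words of length $m$ starting at the positions $-t$, where
$s+\ell\le t<m-s$, are all distinct, because the first failure of the period
reveals $t$. Thus $p_X(m)\ge k(m-2s-\ell)$. So $Z$ is finite, which settles this
case.

\smallskip
\underline{Case 2:} there is no such point. Call a word $(x_i)_{i<0}$
\emph{special} if it is shared by two points that differ at position $0$. In any
infinite subshift $p_X$ is strictly increasing, so a special word exists by
compactness. The two points sharing it are not both periodic. If there are $k$
special words, then $p_X(m+1)-p_X(m)\ge k$ for large $m$. So there are only
finitely many.

Call two points equivalent if, after a shift of one of them, they agree on a
left half-line. Then $Q$ permutes the finitely many classes determined by
special words. Let $x$ belong to one of these classes. As we are in Case~2, $x$
is not periodic on any left half-line. For each $u$ in a subgroup of finite
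index, there is $k(u)$ such that $ux$ and $\ga^{k(u)}x$ agree on a left
half-line. Then $u$ acts as $\ga^{k(u)}$ on the set $X'$ of limit points of
$(x_{i-j})_{i\in\Z}$ as $j\to\infty$. The subshift $X'$ is infinite, since
otherwise $x$ would be periodic on a left half-line. Hence it contains a
non-periodic point.
\end{proof}

\begin{pro}\label{pro:abelian}
If the action is tame, then the group $S$ in Lemma \ref{lem:simple} has prime
order.
\end{pro}

\begin{proof}
Suppose that $S$ is non-abelian, and write $K$ for $K_1$. The group $Q$ acts on
the infinite compact space $X=\Hom(K,S)$. We record $x\in X$ by its restrictions
to the groups $K[j,j+r]$, identified with $K[0,r]$ through $\ga^j$. By Lemma
\ref{lem:windows}(b), this makes $X$ a subshift on which $\ga$ is the shift. Its
words of length $m+1$ correspond to the restrictions of the $x\in X$ to
$K[0,m+r]$.

A finite group $G$ maps onto the direct product of all its quotients isomorphic
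with $S$, so it has at most $|\Aut(S)|\log_2|G|$ surjections to $S$. Hence
$O(m)$ of those restrictions are surjective.

To count the others, let $X_0$ be the finite invariant set of non-surjective
elements of $X$. Choose $\ell$ such that a point of $X_0$ is determined by any
$\ell$ consecutive coordinates. By compactness, there is $c$ such that
$x(K[-c,c])\ne S$ forces $x$ to agree with a point of $X_0$ on the positions
$0,\dots,\ell$. If $x(K[0,m+r])\ne S$, we may apply this at each position from
$c$ to $m-c$. It follows that $x$ agrees with a single point of $X_0$ on all
these positions. So the number of non-surjective restrictions is bounded, and
$p_X(m)=O(m)$.

By Lemma \ref{lem:subshift}, some $x\in X$ has an infinite $Q$-orbit and is
fixed by a subgroup $Q_0$ of rank $n-1$. Then $K/\bigcap_{u\in Q}\ker(ux)$ is an
infinite section centralized by $Q_0$. This contradicts Lemma \ref{lem:rank}.
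\end{proof}

\medskip\noindent
{\bf B. Actions in equal characteristic.}

\smallskip\noindent
In parts B and C, $V$ is a normal section which is an elementary abelian
$p$-group. We regard it as an $\F_p\Ga$-module. An invariant subgroup $A$ of
$H/C_H(V)$ is itself a section, and $A[a,b]$ preserves $V[a,b]$.

\begin{lem}\label{lem:equal}
Let $A\le H/C_H(V)$ be an elementary abelian $p$-group normalized by $\Ga$, and
let $\aug$ be the augmentation ideal of $\F_pA$. Then $\aug^jV=0$ for some $j$.
\end{lem}

\begin{proof}
The submodules $\aug^jV$ are normal sections, and the integers $e(\aug^jV)$ are
eventually constant. Replacing $V$ with one of them, we may assume that
$V/\aug^2V$ is finite. The kernel $A_0$ of the action of $A$ on this quotient
has a finite complement $A_1$, with nilpotent augmentation ideal $\aug_1$. For
$a\in A_0$ we have $(a-1)V\subset\aug^2V$. Since $A$ is abelian, it follows that
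$\aug^jV=\aug_1^jV+\aug^{j+1}V$ for all $j$. So the chain $(\aug^jV)$ becomes
stationary, and we may assume that $V=\aug V$.

Suppose that $V\ne0$. Let $\aug[a,b]$ be the augmentation ideal of $\F_pA[a,b]$.
There is $c$ with $V[0,r]\subset\aug[-c,r+c]\,V[-c,r+c]$. Translating and
iterating as in Proposition \ref{pro:hom}, we get
$$
0\ne V[0,r]\subset\aug[-jc,r+jc]^j\,V[-jc,r+jc]\,.
$$
Write $\F_pA[-jc,r+jc]=\F_p[y_1,\dots,y_k]/(y_1^p,\dots,y_k^p)$, where the
$y_i+1$ form a basis of the group. Some $v\in V[-jc,r+jc]$ is not annihilated by
all monomials of degree at least $j$. Order the monomials by degree and then
lexicographically, and let $m$ be the largest one with $mv\ne0$.

The vectors $m'v$, where $m'$ divides $m$, are linearly independent. Indeed, let
$m'$ be the smallest monomial that occurs in a linear relation. Multiplication
by $m/m'$ annihilates all other terms and gives $mv=0$. Since $m$ involves at
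least $j/p$ variables, $\dim V[-jc,r+jc]\ge2^{j/p}$. But this dimension is
$O(j)$, a contradiction.
\end{proof}

\medskip\noindent
{\bf C. Coprime actions.}

\begin{lem}\label{lem:coprime}
Suppose that the action is tame, and let $\ell\ne p$ be a prime. Then every
invariant elementary abelian $\ell$-subgroup $A$ of $H/C_H(V)$ is finite.
\end{lem}

\begin{proof}
Suppose that $A$ is infinite. Written additively, it is a finitely generated
module over the principal ideal domain $\Lambda=\F_\ell[\ga^{\pm1}]$. A suitable
multiple of $A$ is non-zero and torsion-free. We replace $A$ with a non-zero
invariant subgroup that is free over $\Lambda$ and has the least possible rank.
Let $e_1,\dots,e_k$ be a basis. By minimality, $u-1$ is either zero or injective
on $A$ for each $u\in Q$. By Lemma \ref{lem:rank}, some subgroup $Q'\cong\Z^2$
acts faithfully on $A$. Thus $\det_\Lambda(u-1)\ne0$ for $1\ne u\in Q'$.

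Identify $\F_\ell$ with the group of $\ell$-th roots of unity in
$\overline\F_p$. Under each finite subgroup $A'\le A$, the space
$V\otimes\overline\F_p$ splits into eigenspaces. Call $\theta\in\Hom(A,\F_\ell)$
\emph{present} if, for every such $A'$, the projection of $V[0,r]$ to the
eigenspace of $\theta|_{A'}$ is non-zero. By an inverse limit argument, an
element of $A$ on which all present characters vanish acts trivially on
$V[0,r]$.

Let $\theta$ be present, and let $R$ be a large integer. The constants below do
not depend on $\theta$ or $R$. For $|u|=O(\sqrt R)$, \eqref{eq:shift} shows that
the restriction of $\theta\circ u$ to $A[-3R,3R]$ occurs in
$V[-3R,3R]\otimes\overline\F_p$. This space has dimension $O(R)$. Since $Q'$ has
rank~$2$, two distinct elements of $Q'$ of length $O(\sqrt R)$ give the same
restriction. Their quotient $u_R\ne1$ has length $O(\sqrt R)$, and
$$
\theta\circ(u_R-1)=0\quad\text{on }A[-2R,2R]\,.
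$$
Put $f_R=\det_\Lambda(u_R-1)\ne0$. The entries of the matrix of $u_R$ involve
only powers $\ga^j$ with $|j|=O(\sqrt R)$. The same holds for $f_R$ and for the
adjugate matrix of $u_R-1$. So $f_Re_i=(u_R-1)w_i$, where $w_i\in A[-s,s]$ with
$s=O(\sqrt R)$. Therefore, for some $R_0$ and all $R\ge R_0$, the exponents in
$f_R$ lie in $[-R/10,R/10]$, and
\begin{equation}\label{eq:recurrence}
\theta(\ga^jf_Re_i)=0\quad\text{for }|j|\le R\text{ and all }i\,.
\end{equation}

Fix $i$, and let $s_j=\theta(\ga^jf_{R_0}e_i)$. We show by induction on
$R\ge R_0$ that $s_j=0$ for $|j|\le R$. For $R=R_0$, this is
\eqref{eq:recurrence}. For $R>R_0$, write $f_{2R}=\sum_mc_m\ga^m$, where
$|m|\le R/5$. Applying \eqref{eq:recurrence} with $2R$, we get
$$
\sum_mc_m\,s_{j+m}=\theta(\ga^jf_{R_0}f_{2R}\,e_i)=0\quad\text{for }|j|\le3R/2\,.
$$
Choose $j$ so that the highest term with $c_m\ne0$ has $j+m=R$. The other terms
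vanish by induction, so $s_R=0$. Symmetrically, $s_{-R}=0$.

Thus $\theta$ vanishes on $f_{R_0}A$. As $\theta$ varies, there are only
finitely many possibilities for $f_{R_0}$; let $f$ be their product. The
subgroup $fA\ne0$ acts trivially on $V[0,r]$. Being $\ga$-invariant, it acts
trivially on $V$. This is impossible in $H/C_H(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nilpotent}]
By Theorem \ref{thm:series} and Proposition \ref{pro:abelian}, $H$ has a finite
series, normal in $\Ga$, whose infinite factors are elementary abelian. If
$e(H)$ is a prime power, all these factors belong to the same prime. We shall
refine the series so that $H$ acts on each factor through a finite group. The
common centralizer in $H$ of the factors is then nilpotent, of finite index, and
normal in $\Ga$.

Let $V$ be an infinite factor, of exponent $p$. By Lemma \ref{lem:windows}(d),
it has a largest finite submodule. We factor this out, so that all non-zero
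submodules are infinite. By induction on $e(V)$, it suffices to find one
non-zero submodule on which $H$ acts through a finite group. Replace $V$ with a
non-zero submodule whose centralizer in $H$ is maximal. Then $\bar H=H/C_H(V)$
acts faithfully on every non-zero submodule.

Suppose that $\bar H$ is infinite. The image of the series provides subgroups
$F\le B_1\le\bar H$, normalized by $\Ga$, such that $F$ is finite and $B_1/F$ is
an infinite elementary abelian $\ell$-group. The centralizer $C_{B_1}(F)$ has
finite index in $B_1$ and is nilpotent of class at most $2$. Let $B$ be its
$\ell$-primary part. It is infinite, normalized by $\Ga$, and $B'\le F$ is
finite. Let $A\ne1$ be the group of elements of order dividing $\ell$ in the
centre of $B$.

If $\ell=p$, then by Lemma \ref{lem:equal}, $A$ acts trivially on a non-zero
submodule, a contradiction.

So $\ell\ne p$, and the action is tame. Let $B_0$ be the subgroup of those
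$x\in B$ for which $(x-1)V$ is finite. The sum of the spaces $(x-1)V$ with
$x\in B_0\cap B'$ is a finite submodule, hence zero. Thus $B_0\cap B'=1$.

On the other hand, $B[a,b]^\circ\le B_0$ for every window. Indeed, $V/V[a,b]$ is
the union of a chain of $B[a,b]$-submodules whose successive quotients have at
most $\Delta$ elements. An element of $B[a,b]^\circ$ acts trivially on these
quotients. Since its order is prime to $p$, it acts trivially on $V/V[a,b]$.

Now \eqref{eq:konig}, applied to the non-trivial elements of $B'$, gives a
normal subgroup of finite index in $B$ that meets $B'$ trivially. This subgroup
is central. So the centre of $B$ is infinite, and since it has finite exponent,
$A$ is infinite. This contradicts Lemma \ref{lem:coprime}.
\end{proof}

\section{Quasi-isometries}\label{qi}

Let $\Ga$ be a finitely generated group which is quasi-isometric with
$\DL_d(q)$. We pass freely to subgroups of finite index.

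\medskip\noindent
{\bf A. Two trees.}

\begin{proof}[Proof of Theorem \ref{thm:two}, and of Theorem \ref{thm:main} for $d=2$]
By {\sc Eskin, Fisher and Whyte}~\cite{EFW}, $\Ga$ acts properly and
co-compactly by isometries on $\DL_2(m)$, where $m$ and $q$ have a common power.
We may assume that it acts through $\Af$. Then \eqref{eq:setting} holds, with
$h_2=-h_1$ and $n=1$. Proposition \ref{pro:split} and Theorem \ref{thm:series}
give the first statement of Theorem \ref{thm:two}.

Take $\ga$ with $k=h_1(\ga)>0$. The window $H[0,j]$ is the stabilizer in $H$ of
$(o_1,\ga^jo_2)$. Let $Y_j$ be the set of all $o_1x_2\in\DL_2(m)$ for which
$\ga^jo_2$ is an ancestor of $x_2$. For large $j$, $|Y_j|$ is a constant
multiple of $m^{kj}$. An element of $\Ga$ that maps one point of $Y_j$ to
another lies in $H[0,j]$. Hence $H[0,j]$ acts on $Y_j$ with boundedly many
orbits and stabilizers of bounded order. Therefore $e(H)=m^k$, which has the
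same prime divisors as $q$.

If $q$ is a prime power, Theorem \ref{thm:nilpotent} now gives Theorem
\ref{thm:main}. If no non-abelian simple group has order dividing a power of
$q$, then all infinite factors in Theorem \ref{thm:series} are abelian. The
centralizer in $\Ga$ of the finite factors is then solvable and of finite index.

Conversely, let $S$ be a non-abelian simple group whose order divides $q^s$, and
let $F$ be its product with a cyclic group of order $q^s/|S|$. Then $F\wr\Z$ is
not virtually solvable, and its Cayley graph $\DL_2(q^s)$ is quasi-isometric
with $\DL_2(q)$.
\end{proof}

\medskip\noindent
{\bf B. Three or more trees.}

\smallskip\noindent
Let $d\ge3$ and $\DL=\DL_d(q)$. Replacing $q$ with a power, we may assume that
$\DL$ is one of the Cayley graphs of~\cite{BNW}. We use two known results. The
first is part of the description of the quasi-isometries of $\DL$
in~\cite{DPT}, which rests on~\cite{Pe}. The second is due to {\sc Mosher,
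Sageev and Whyte}~\cite[Theorem 1]{MSW}.

\begin{thm}\label{thm:DPT}
For every quasi-isometry $\phi$ of $\DL$ there is $\sigma\in\SF_d$ such that
$\Hor\circ\phi-\sigma\circ\Hor$ is bounded.
\end{thm}

\begin{thm}\label{thm:MSW}
Every co-bounded quasi-action of a group on $\T_q$ is quasi-conjugate to an
isometric action on a tree of bounded degree.
\end{thm}

We do not need a uniform bound in Theorem \ref{thm:DPT}, because of the
following.

\begin{lem}\label{lem:uniform}
There are a quasi-isometry $f:\Ga\to\DL$ and a subgroup $\Ga_0$ of finite index
such that, for $\eta=\Hor\circ f$, the function $\eta(gx)-\eta(g)-\eta(x)$ is
bounded on $\Ga_0\times\Ga$.
\end{lem}

\begin{proof}
Consider the quasi-isometries $f:\Ga\to\DL$ with fixed large constants which
send $1$ to a fixed vertex of height $0$. The functions $\Hor\circ f$ form a
non-empty compact space under pointwise convergence. As $\Af$ is transitive,
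$\Ga$ acts on this space by $(g\eta)(x)=\eta(g^{-1}x)-\eta(g^{-1})$. Choose a
minimal non-empty closed invariant subset $\Omega$, and $\eta\in\Omega$. By
Theorem \ref{thm:DPT}, $\Omega$ is the union of the closed sets
$$
\Omega_m=\{\eta'\in\Omega:\|\eta'-\sigma\circ\eta\|_\infty\le m
\text{ for some }\sigma\in\SF_d\}\,.
$$
By Baire's theorem, one of them has non-empty interior. By minimality, finitely
many of its translates cover $\Omega$. Each translate lies in some
$\Omega_{m'}$. Hence $\Omega=\Omega_m$ for some $m$.

The elements $g$ for which $g\eta-\eta$ is bounded form a subgroup $\Ga_0$ of
index at most $d!$. Since $\sigma\circ\eta-\eta$ is unbounded for $\sigma\ne1$,
we get $\|g\eta-\eta\|_\infty\le m$ for all $g\in\Ga_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d\ge3$]
Conjugating left multiplication by $f$ gives a co-bounded quasi-action
$(\phi_g)$ of $\Ga_0$ on $\DL$. By Lemma \ref{lem:uniform}, $\phi_g$ shifts all
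heights by $\eta(g)$, up to a uniformly bounded error.

Suppose that $x,y\in\DL$ have $x_i=y_i$. Since $d\ge3$, they are joined by a
path with constant $i$-th coordinate: the points with that coordinate form a
copy of the connected graph $\DL_{d-1}(q)$. The image of this path under
$\phi_g$ projects to a sequence in $\T_q$ with bounded steps, along which $\hor$
varies by a bounded amount. In a tree, such a sequence has bounded diameter.
Hence $(\phi_gx)_i$ depends only on $x_i$, up to a uniformly bounded error. So
the quasi-action descends to a co-bounded quasi-action on the $i$-th tree, which
fixes the distinguished end.

Theorem \ref{thm:MSW} turns this into an action on a locally finite tree $T_i$,
fixing an end $\om_i$. Co-boundedness implies $h_i\ne0$. The action on
$\prod_iT_i$ is proper, because $f$ is proper as a map to $\T_q^{\,d}$. Thus
\eqref{eq:setting} holds for $\Ga_0$.

In particular, $\Ga_0$ is amenable. So the $i$-th coordinate $\eta_i$ of $\eta$,
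being a quasi-morphism, is at bounded distance from a homomorphism
$\bar\eta_i:\Ga_0\to\mathbb R$. If $h_i(g)=0$, then $g$ has bounded orbits in
$T_i$, and $\bar\eta_i(g)=0$. If $h_i(g)<0$, then the positive powers of $g$
trace a quasi-geodesic to $\om_i$, and $\bar\eta_i(g)<0$. Hence $h_i$ is a
positive multiple of $\bar\eta_i$.

As $\eta(\Ga_0)$ is coarsely dense in $\A_{d-1}$, the only linear relation
between the $\bar\eta_i$, up to scalars, is $\sum_i\bar\eta_i=0$. Therefore
$n=d-1$. Since $d\ge3$, no two of the $h_i$ are proportional, and the action is
tame. Proposition \ref{pro:split} and Theorem \ref{thm:nilpotent} complete the
proof.
\end{proof}

\section{Cube complexes}\label{cubes}

Theorem \ref{thm:tits} is trivial for finite groups. For infinite ones, it
follows from Proposition \ref{pro:split}, Theorem \ref{thm:series}, Lemma
\ref{lem:fp} and Theorem \ref{thm:nilpotent}, once we have the next reduction.
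The level function in its proof is modelled on the transfer characters in
Caprace's appendix to~\cite{CFI}.

\begin{pro}\label{pro:cubes}
Let $\Ga$ be an infinite, finitely generated group with no non-abelian free
subgroup, acting properly on a {\rm CAT(0)} cube complex $X$ of bounded degree.
Then a subgroup of finite index acts on finitely many locally finite trees,
fixing an end of each, in such a way that \eqref{eq:setting} holds.
\end{pro}

\begin{proof}
The complex is finite-dimensional. The convex hull of an orbit has finitely many
orbits of hyperplanes, as $\Ga$ is finitely generated. By
\cite[Propositions 3.2 and 3.5]{CS}, we may subdivide and pass to an invariant
convex subcomplex in which every half-space $\ks$ satisfies
$\ks\subsetneq g\ks$ for some $g\in\Ga$. This property is inherited by subgroups
of finite index.

The Roller compactification $\overline X$ consists of the choices of one side
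for each hyperplane such that any two chosen half-spaces intersect. A group
acting on a finite-dimensional CAT(0) cube complex either contains a non-abelian
free group or has a finite orbit in $\overline X$; see {\sc Fern\'os}~\cite{Fe}
and \cite[Theorem F]{CS}. So we may assume that $\Ga$ fixes a point
$\om\in\overline X$.

Join two points of $\overline X$ when they differ on exactly one hyperplane.
Points that differ on $m$ hyperplanes are at distance $m$ in this graph. The
graph has bounded degree. Indeed, no two hyperplanes dual to edges at a given
point are separated by a third hyperplane. By the Helly property, the carriers
of any finite number of them share a vertex of $X$.

Let $\mathcal P$ be the set of half-spaces that do not contain $\om$, ordered by
inclusion. For a vertex $x$ and for $\ks\in\mathcal P$, put
$$
U(x)=\{\ks'\in\mathcal P:x\in\ks'\}\quad\text{and}\quad
U(\ks)=\{\ks'\in\mathcal P:\ks\subset\ks'\}\,.
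$$
Reversing the choices of $\om$ on the hyperplanes of $U(\ks)$ gives a point
$\xi_\ks\in\overline X$, which determines $\ks$.

Fix $x$. Incomparable members of $U(x)$ have crossing hyperplanes, so by
Dilworth's theorem $U(x)$ is a finite union of chains. Each chain is finite or
of the order type of $\mathbb N$. The set $U(\ks)\setminus U(x)$ is finite, and
$U(\ks)$ meets each chain in a final segment, possibly empty. Thus, up to finite
symmetric difference, there are only finitely many sets $U(\ks)$. Passing to a
subgroup of finite index, we assume that $U(g\ks)$ and $U(\ks)$ have finite
symmetric difference for all $g$ and $\ks$.

Let $\ks_1,\dots,\ks_d$ be the minimal members of $U(x)$. An element that
stabilizes all of them preserves $U(x)$ and fixes $x$. So it suffices to
construct, for each $i$, a locally finite tree with a fixed end, a non-zero
Busemann character, and a vertex whose stabilizer is that of $\ks_i$.

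On the orbit $O=\Ga\ks_i$, define the \emph{level}
$$
\lambda(\ks)=|U(\ks_i)\setminus U(\ks)|-|U(\ks)\setminus U(\ks_i)|\,.
$$
Each $g\in\Ga$ changes $\lambda$ by a constant. For $\ks\subset\ks'$ in $O$, the
difference $\lambda(\ks')-\lambda(\ks)$ is the distance from $\xi_\ks$ to
$\xi_{\ks'}$. By the first paragraph, there is $m>0$ such that each $\ks\in O$
is contained in a member of $O$ of level $\lambda(\ks)+m$.

The vertices of $T_i$ are the pairs
$$
(j,E)\,,\quad E=\{\ks'\in O\cap U(\ks):\lambda(\ks')\ge j\}\,,\quad
\text{where }\ks\in O\text{ and }j\ge\lambda(\ks)\,.
$$
The predecessor of $(j,E)$ is $(j+1,E')$, where $E'$ arises from $E$ by deleting
the members of level $j$. Any two vertices have a common ancestor, because the
sets $U(\ks)$, $\ks\in O$, have finite symmetric differences. So $T_i$ is a tree
on which $\Ga$ acts with a fixed end and non-zero Busemann character. The vertex
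given by $\ks=\ks_i$ and $j=0$ has the same stabilizer as $\ks_i$.

It remains to check that $(j+1,E')$ has finitely many successors $(j,E)$. The
members of $E'$ of level $j+m$ cross pairwise, so there are finitely many. Every
$\ks\in E\setminus E'$ lies in one of them, say $\ks'$, and then $\xi_\ks$ is at
distance $m$ from $\xi_{\ks'}$. The degree bound leaves finitely many choices
for $\ks$, and hence for $E$.
\end{proof}

\section{Cayley graphs}\label{cayley}

The stabilizers studied above also give an obstruction to simply transitive
actions. The averaging step below is the one behind Plotkin's bound for codes.

\begin{pro}\label{pro:cayley}
Let $q$ be odd and square-free, with $\sum_{p\mid q}\frac{\log p}{p}>
\frac{\log3}{2}$; for example, $q=15$. Then $\DL_d(q)$ is not a Cayley graph for
any sufficiently large $d$.
\end{pro}

\begin{proof}
Suppose that $\Ga\le\SF_d\ltimes\Af$ acts simply transitively. Automorphisms
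permute the fibres of $\Hor$, so the stabilizer $\Ga_Y$ of $Y=\Hor^{-1}(0)$ acts
simply transitively on $Y$. Put $H=\Ga_Y\cap\Af$ and $W=\Ga_Y/H\le\SF_d$. Then
$H$ has $|W|$ orbits on $Y$.

For $b\in\T_q^{\,d}$, let $m(b)=-\sum_i\hor(b_i)$, and let $H_b$ be its
stabilizer. Choose the $b_i$ to be distant common ancestors of the coordinates
of a set of orbit representatives. Then $H_b$ acts freely, with $|W|$ orbits, on
the $q^{m(b)}$ points of $Y$ that descend from $b$. Thus $|H_b|\,|W|=q^{m(b)}$,
and $|W|$ is odd.

Let $p\mid q$ be prime, and let $p^t$ be the largest power of $p$ dividing
$|W|$. Then $p^{m(b)-t}$ divides $|H_b|$. As $p^2\nmid q$, some successor of
$b_1$ has an $H_b$-orbit whose size is not divisible by $p^2$. Replacing $b_1$
with this successor lowers $m(b)$ by one and preserves the divisibility. So for
any $s\ge1$, we find $b$ with $m(b)=t+s$ and a subgroup $P\le H_b$ of order
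$p^s$.

For each $i$, choose a successor of $b_i$ whose $P$-orbit has size at most $p$.
By averaging, some $g\in P\setminus\{1\}$ fixes at least
$d(p^{s-1}-1)/(p^s-1)\ge d(p^{-1}-p^{-s})$ of these $d$ successors. If it fixed
$t+s$ of them, it would fix a vertex of $\DL_d(q)$. Hence
$t+s>d(p^{-1}-p^{-s})$. With $s=\lceil\log_pd\rceil$, we obtain
$$
\log|W|\ge d\sum_{p\mid q}\frac{\log p}{p}-O(\log d)\,.
$$
But a subgroup of odd order in $\SF_d$ has at most $3^{(d-1)/2}$ elements, by
{\sc Dixon}~\cite{Di}. This bounds $d$.
\end{proof}

\begin{rmk}
(a) The argument does not decide whether $\DL_4(2)$, the first case left open
in~\cite{BNW}, is a Cayley graph.

(b) Theorem \ref{thm:main} gives the algebraic structure of the groups in a
quasi-isometry class, but it does not list them up to commensurability. For
that, one would have to determine which nilpotent groups $N$, with which actions
of $\Z^{d-1}$, occur.
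\end{rmk}

\begin{thebibliography}{99}

\bibitem{BNW} L. Bartholdi, M. Neuhauser and W. Woess, \emph{Horocyclic products
of trees}, J. Eur. Math. Soc. 10 (2008), 771--816.

\bibitem{BS} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble
groups}, Comment. Math. Helv. 53 (1978), 258--278.

\bibitem{CS} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube
complexes}, Geom. Funct. Anal. 21 (2011), 851--891.

\bibitem{CFI} I. Chatterji, T. Fern\'os and A. Iozzi, \emph{The median class and
superrigidity of actions on CAT(0) cube complexes}, with an appendix by P.-E.
Caprace, J. Topol. 9 (2016), 349--400.

\bibitem{CFK} Y. Cornulier, D. Fisher and N. Kashyap, \emph{Cross-wired
lamplighter groups}, New York J. Math. 18 (2012), 667--677.

\bibitem{CK} V. Cyr and B. Kra, \emph{The automorphism group of a shift of
linear growth: beyond transitivity}, Forum Math. Sigma 3 (2015), e5.

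\bibitem{Di} J. D. Dixon, \emph{The maximum order of the group of a tournament},
Canad. Math. Bull. 10 (1967), 503--505.

\bibitem{DDMP} S. Donoso, F. Durand, A. Maass and S. Petite, \emph{On
automorphism groups of low complexity subshifts}, Ergodic Theory Dynam. Systems
36 (2016), 64--95.

\bibitem{DPT} T. Dymarz, I. Peng and J. Taback, \emph{Bilipschitz versus
quasi-isometric equivalence for higher rank lamplighter groups} (2015).

\bibitem{Dy} A. Dyubina, \emph{Instability of the virtual solvability and the
property of being virtually torsion-free for quasi-isometric groups}, Internat.
Math. Res. Notices 2000, no.~21, 1097--1101.

\bibitem{EFW} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of
quasi-isometries II: rigidity for Sol and lamplighter groups}, Ann. of Math. 177
(2013), 869--910.

\bibitem{Fa} D. S. Farley, \emph{Finiteness and CAT(0) properties of diagram
groups}, Topology 42 (2003), 1065--1082.

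\bibitem{Fe} T. Fern\'os, \emph{The Furstenberg-Poisson boundary and CAT(0) cube
complexes}, Ergodic Theory Dynam. Systems 38 (2018), 2180--2223.

\bibitem{GW1} H. Gl\"ockner and G. A. Willis, \emph{Classification of the simple
factors appearing in composition series of totally disconnected contraction
groups}, J. Reine Angew. Math. 643 (2010), 141--169.

\bibitem{GW2} H. Gl\"ockner and G. A. Willis, \emph{Locally pro-$p$ contraction
groups are nilpotent}, J. Reine Angew. Math. 781 (2021), 85--103.

\bibitem{MSW} L. Mosher, M. Sageev and K. Whyte, \emph{Quasi-actions on trees I.
Bounded valence}, Ann. of Math. 158 (2003), 115--164.

\bibitem{Pe} I. Peng, \emph{Coarse differentiation and quasi-isometries of a
class of solvable Lie groups I, II}, Geom. Topol. 15 (2011), 1883--1925 and
1927--1981.

\bibitem{SW} M. Sageev and D. T. Wise, \emph{The Tits alternative for CAT(0)
cubical complexes}, Bull. London Math. Soc. 37 (2005), 706--710.

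\end{thebibliography}

\end{document}
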